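\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
}

\begin{document}

\def\tr{{\rm tr}\,}
\def\HH{\mathbb H}

\title{Kodaira fibrations with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct a Kodaira fibration that has a locally $\rm CAT(0)$ metric and a word-hyperbolic fundamental group. Consequently there is a compact holomorphic family of smooth curves over a curve whose monodromy is injective, convex cocompact and purely pseudo-Anosov. The surface is a ramified cover of the square of a curve, branched over disjoint graphs of automorphisms. The main step is to find such graphs, for a cover of the Bolza curve, that together cross every flat of the bidisk.
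\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the large scale geometry of {\it Kodaira fibrations}. These are compact complex surfaces $M$ with a holomorphic submersion onto a curve whose fibers are connected and not all isomorphic. The base and the fiber have genus at least two, so $\pi_1(M)$ is an extension of one surface group by another. The familiar examples, due to Kodaira \cite{Ko} and Atiyah \cite{At}, are ramified covers of a product of two curves, branched along disjoint graphs of covering maps. Such graphs are totally geodesic, so the examples are locally $\rm CAT(0)$, see \cite{LP}. However, they inherit flat tori from the product.

Kapovich \cite{Ka} proved that a Kodaira fibration is never a quotient of the complex ball, and asked if an extension of a surface group by a surface group can be word-hyperbolic. Farb and Mosher \cite{FM} related this question to convex cocompact subgroups of mapping class groups; see \cite{DDLRS} for a recent discussion. Kent and Leininger \cite{KL} found the first smooth surface bundles over surfaces with no $\mathbb Z^2$ in the fundamental group. Their construction starts from a hyperbolic $3$-manifold and does not provide a complex structure. In fact many of these bundles have signature zero \cite{LMR}, while a Kodaira fibration has positive signature.

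We settle the holomorphic form of the problem: a Kodaira fibration can have a word-hyperbolic fundamental group. To our knowledge, it was not known even that this group can be free of subgroups $\mathbb Z^2$.

Our setting is close to that of Panov's article \cite{P}. There a singular metric is pulled back to ramified covers branched along geodesic complex curves. The geodesics that could spoil the curvature condition are projected to a real surface, where they are either forced to intersect themselves or removed by passing to a large finite cover. We treat flat planes in a loosely analogous way. Our branch curves are disjoint, so the local criteria of \cite{P} at multiple points are not needed, and all the difficulty is global.

\subsection{A criterion for hyperbolicity}

Curves of genus at least two always carry their hyperbolic metrics. Two geodesics {\it cross} if they have a transversal intersection.

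\begin{definition}
A set $S$ of holomorphic automorphisms of a curve $C$ is {\it disjoint} if the graphs of its elements are pairwise disjoint in $C\times C$. It is {\it blocking} if for any two complete geodesics $\alpha,\beta$ on $C$, possibly equal, there is $s\in S$ such that $s\alpha$ crosses $\beta$.
\end{definition}

\begin{theorem}\label{cover}
Let $S$ be a disjoint blocking set of automorphisms of a compact curve $C$ of genus at least two. Then there is a smooth complex surface $M$ with a finite holomorphic map $M\to C\times C$, branched only over the graphs of elements of $S$, such that:

1) $M$ is a Kodaira fibration over an unramified cover of each factor.

2) The pullback of the product metric is locally $\rm CAT(0)$, and $\pi_1(M)$ is word-hyperbolic.
\end{theorem}

Destroying flats by branching goes back to Gromov \cite{Gr} and Brady \cite{Br}. According to \cite{KL}, Thurston proposed to look for purely pseudo-Anosov surface groups using complicated multisections of $C\times C$, and Wright formulated a filling condition for a single homeomorphism that resembles our blocking condition.

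\subsection{Construction of curves and complex surfaces}

The {\it Bolza curve} is the genus two curve $y^2=z(z^4-1)$. It has a disjoint set of three automorphisms, which was used by Catanese and Rollenske \cite{CR} to produce Kodaira fibrations of large slope. We show that this set is close to being blocking, and correct it on a cover.

\begin{theorem}\label{blocking}
Some finite unramified cover of the Bolza curve has a disjoint blocking set of automorphisms.
\end{theorem}

The two theorems together give our main result.

\begin{theorem}\label{main}
There exists a Kodaira fibration with a locally $\rm CAT(0)$ metric and a word-hyperbolic fundamental group.
\end{theorem}

\begin{corollary}\label{monodromy}
For some $g\ge 2$ there is a holomorphic family of smooth curves of genus $g$ over a compact curve $B$ of genus at least two, whose monodromy $\pi_1(B)\to {\rm Mod}_g$ is injective and has convex cocompact image. In particular every non-trivial element of $\pi_1(B)$ has pseudo-Anosov monodromy.
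\end{corollary}

\section{Generalities about flats and geodesics, and proof of Corollary \ref{monodromy}}

We quote three results. The first is in \cite{Gr}, Section 4.4, and in \cite{CD}. The second is Theorem III.H.1.5 of \cite{BH}. The third is proven in \cite{FM}.

\begin{theorem}\label{branched}
The double cover of a Hadamard manifold branched along a complete connected totally geodesic submanifold of codimension two is $\rm CAT(0)$.
\end{theorem}

\begin{theorem}\label{flatplane}
A proper cocompact $\rm CAT(0)$ space is Gromov hyperbolic if and only if it contains no isometrically embedded Euclidean plane.
\end{theorem}

\begin{theorem}\label{FarbMosher}
Suppose that a word-hyperbolic group has a normal subgroup isomorphic to the fundamental group of a closed surface of genus $g\ge2$. Then the homomorphism from the quotient to the mapping class group has finite kernel and convex cocompact image. Elements of infinite order in this image are pseudo-Anosov.
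\end{theorem}

{\bf Proof of Corollary \ref{monodromy}.} Apply Theorem \ref{FarbMosher} to the fibration of Theorem \ref{main}. The kernel is trivial because $\pi_1(B)$ has no torsion.

\hfill $\square$

{\bf Geodesic sets.} Let $C$ be a compact hyperbolic curve. A {\it geodesic set} is a non-empty compact union of complete geodesics in the projectivized tangent bundle of $C$. The words {\it connected} and {\it disjoint} will refer to images in $C$. A geodesic set is {\it minimal} if it contains no smaller one. If a minimal set meets a geodesic set $L$ without crossing it, then it is contained in $L$. A geodesic set is {\it wide} if it is connected and is not a simple closed geodesic. The next lemma is standard.

\begin{lemma}\label{span}
To each wide set $L$ one can associate a component $Y^\circ(L)$ of the complement of a (possibly empty) union of disjoint simple closed geodesics, with the following properties. Its closure $Y(L)$ is called the {\it span} of $L$.

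1) All complete geodesics in a small neighborhood of $L$ lie in $Y(L)$.

2) A geodesic set disjoint from $L$ is disjoint from $Y^\circ(L)$.

3) If $L$ and $L'$ are disjoint wide sets, then $Y^\circ(L)\cap Y^\circ(L')=\emptyset$.
\end{lemma}

{\bf Proof.} Take compact connected subsurfaces forming a decreasing basis of neighborhoods of $L$, and add to each its complementary disks. We get a decreasing sequence of incompressible subsurfaces, so their isotopy class stabilizes. They are not disks or annuli since $L$ is wide. Let $Y^\circ(L)$ be the geodesic representative of their interior. Now use two facts: a complete geodesic contained in an incompressible subsurface lies in its closed geodesic representative, and disjoint incompressible subsurfaces have representatives that meet at most along boundary geodesics.

\hfill $\square$

A Hausdorff limit of minimal sets $A_n$ is connected. If it is a simple closed geodesic, then $A_n$ coincides with it for large $n$.

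{\bf Flats.} Write $C=\HH/\Gamma$, where $\HH$ is the hyperbolic plane, and let $\Delta\subset {\rm PSL}_2(\mathbb R)$ be the group of all lifts of automorphisms of $C$. A {\it flat} in $X=\HH\times\HH$ is a product $F=\ell_1\times\ell_2$ of two geodesics. We say that $s\in\Delta$ {\it crosses} $F$ if $s\ell_1$ crosses $\ell_2$. This means that the graph of $s$ meets $F$ transversally, at a single point. For $T\subset\Delta$ denote by $T(F)$ the set of elements of $T$ that cross $F$.

Call $T$ {\it periodic} if it is a union of cosets of a subgroup $\Gamma_0\subset\Gamma$ that is normal and of finite index in $\Delta$. Then $T$ can be viewed as a set of automorphisms of $C_0=\HH/\Gamma_0$. This set is blocking exactly when $T(F)\neq\emptyset$ for all flats $F$.

A flat is {\it recurrent} if $\ell_1$ and $\ell_2$ project into minimal sets. This does not depend on whether we project to $C$ or to a finite cover. Crossing is an open condition, and every geodesic set contains a minimal one. Hence {\it a periodic set that crosses all recurrent flats is blocking}.

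\section{Blocking sets on covers of the Bolza curve}

In this section we prove Theorem \ref{blocking}. Here is an outline. We take six automorphisms $p_j,p_j'$ of the Bolza curve, $j=1,2,3$, whose graphs are disjoint except that $p_j$ meets $p_j'$. The recurrent flats not crossed by $p_1,p_2,p_3$ always involve a simple closed geodesic, and are crossed by some $p_j'$ (Proposition \ref{missed}). So we add a very sparse periodic set of lifts of $p_j'$, and discard the lifts of $p_j$ that they meet (Proposition \ref{exchange}). We have to make sure that no flat loses all its crossings. This is delicate only near certain {\it special} pairs of closed geodesics, and because of them the exchange is performed twice.

\subsection{Six automorphisms}

In this section $C=\HH/\Gamma$ is the Bolza curve. Identify the $z$-sphere with the sphere of imaginary unit quaternions, so that the branch points are the vertices $\pm e_1,\pm e_2,\pm e_3$ of the octahedron, where $e_1,e_2,e_3$ are the usual imaginary units. All rotations of the octahedron lift to $C$. The lifts of the tetrahedral subgroup form the group $G$ of $24$ Hurwitz units, which acts on the sphere by conjugation. The element $-1$ is the hyperelliptic involution. The quotient $C/G$ is a sphere with conical points of orders $3,3,4$. In particular {\it elements of order $6$ have no fixed points on $C$}.

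We recall some facts about genus two, see \cite{HS}. Simple closed geodesics are invariant under $-1$. A non-separating one covers an embedded arc between two branch points, called its {\it ends}. A separating one bounds two one-holed tori, each containing three branch points. Distinct separating simple closed geodesics cross. Distinct non-separating ones lying in a one-holed torus cross too, and all their crossings have the same sign.

The group $H_1(C,\mathbb F_2)$ consists of even sets of branch points modulo complement, and the intersection form counts common points. The class of a non-separating geodesic is its pair of ends. The class of a product of an even number of half-turns of $\HH$ covering $-1$ is the sum of the corresponding branch points.

\begin{lemma}\label{group}
1) For $g\in G$ the operator $g+g^{-1}$ on $H_1(C,\mathbb R)$ equals $2\,{\rm Re}\,g$.

2) There is no $G$-invariant geodesic lamination on $C$.
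\end{lemma}

{\bf Proof.} 1) The element $-1$ acts as $-1$, which settles orders $1,2,4$. If $g$ has order $6$ then $g^3=-1$, and its trace is $2$ by the Lefschetz formula. So all its eigenvalues are $e^{\pm\pi i/3}$. For order $3$ consider $-g$.

2) Such a lamination would carry a non-zero $G$-invariant transverse measure. Earthquakes along this measure \cite{Ke} would give a non-constant path of $G$-invariant points in Teichm\"uller space. But the triangle orbifold $C/G$ is rigid.

\hfill $\square$

The six quaternions $\frac12(1+e_1)(1\pm e_j)$ belong to $G$. Compose them on the left with one automorphism of $C$ that covers the rotation defined by $(1-e_1)/\sqrt2$. Denote the results by $p_j$ for the sign $+$ and by $p_j'$ for the sign $-$. Then $p_j$ covers the positive quarter-turn about $e_j$, and $p_j'$ covers the negative one. We have $p_j^{-1}p_j'=-e_j$. For any other pair $s,t$ of the six, $s^{-1}t$ has real part $\frac12$ and so has order $6$. Therefore {\it the only graphs that meet are those of $p_j$ and $p_j'$}. The elements $p_i^{-1}p_j$ generate $G$.

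By Lemma \ref{group} 1), for an invariant scalar product and a unit vector $x\in H_1(C,\mathbb R)$, the six vectors $p_jx$, $p_j'x$ have the same Gram matrix as the quaternions $(1\pm e_j)/\sqrt2$. This gives the following.

\begin{lemma}\label{independent}
Let $x\ne0$. Any three of the vectors $p_jx$, $p_j'x$ are linearly independent. For each $j$ the vectors $p_1x,p_2x,p_3x,p_j'x$ form a basis of $H_1(C,\mathbb R)$.
\end{lemma}

The inverses of our six automorphisms have the same properties, after a rotation of the octahedron and a renumbering. So each statement below remains true if we exchange the two factors of $C\times C$ and pass to inverses. We will refer to this as {\it symmetry}.

\subsection{Pairs of geodesics missed by three automorphisms}

Call a pair $(A,B)$ of geodesic sets on $C$ {\it missed} if none of $p_1A,p_2A,p_3A$ crosses $B$.

\begin{lemma}\label{partner}
Let $(A,L)$ be a missed pair with $A$ minimal and $L$ wide. Then $A$ is a non-separating simple closed geodesic, and $Y(L)$ is a one-holed torus. One of the curves $p_iA$ lies in $Y(L)$. The other two cross and span the complementary torus.
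\end{lemma}

{\bf Proof.} Since $C$ has area $4\pi$, the spans of two disjoint wide sets have area $2\pi$ and are complementary.

Suppose that $A$ is wide. If some $p_iA$ lies in $L$, replace $L$ by $p_iA$. Now each $p_iA$ is either equal to $L$ or disjoint from it. If all three are equal to $L$, then $A$ is a $G$-invariant lamination. Otherwise $\partial Y(A)$ is non-empty and every $p_i$ maps it onto $\partial Y(L)$, so it is $G$-invariant. Both cases contradict Lemma \ref{group} 2). Hence $A$ is a simple closed geodesic.

Two of the curves $p_iA$ cross. If $A$ separates, this is because they are not all equal. If it does not, this is because their classes are independent and so cannot span an isotropic subspace. Neither of the two crossing curves can lie in $L$, so both are disjoint from $L$. Their span is complementary to $Y(L)$, and it is a one-holed torus since a pair of pants contains no crossing simple closed geodesics. In particular $A$ is non-separating. The third curve lies in $L$ or is disjoint from $L$, so it does not cross $\partial Y(L)$. By Lemma \ref{independent} it is not in the same torus as the first two.

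\hfill $\square$

\begin{definition}
A simple closed geodesic is {\it $j$-regular} in each of the following two cases. Either it is non-separating and has no end at $\pm e_j$, or it is separating and divides the branch points into two opposite faces of the octahedron.
\end{definition}

Every non-separating simple closed geodesic is $j$-regular for some $j$. Note also that $p_j$ and $p_j'$ preserve the set of $j$-regular geodesics.

\begin{proposition}\label{missed}
Let $(A,B)$ be a missed pair of minimal sets. Then there is $j$ such that $p_j'A$ crosses $B$ and one of $A$, $B$ is a $j$-regular geodesic. If $A$ and $B$ are both non-separating simple closed geodesics, then $p_j'A$ crosses $B$ for all $j$.
\end{proposition}

{\bf Proof.} If both are non-separating simple closed geodesics, the class of $B$ has zero intersection with the three classes $p_i[A]$. By Lemma \ref{independent} its intersection with each $p_j'[A]$ is non-zero. This proves both claims in this case.

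Suppose that $B$ is wide. By Lemma \ref{partner} one curve $d=p_kA$ lies in the torus $Y(B)$, and the pair $(A,d)$ is missed. Since $B$ is minimal it is disjoint from $d$, so $Y^\circ(B)$ is the pair of pants obtained by cutting this torus along $d$. Each $p_j'A$ crosses $d$. Hence it enters $Y^\circ(B)$, and so it crosses $B$. It remains to choose $j$ for which $A$ is $j$-regular. The case of wide $A$ follows by symmetry.

The curves $A$ and $B$ cannot both be separating simple closed geodesics, since then $p_iA=B$ for all $i$. So by symmetry we are left with $A$ non-separating and $B$ separating. Each torus bounded by $B$ contains at most two of the six curves $p_iA,p_i'A$. Hence some $p_j'A$ crosses $B$. One of the tori contains two curves $p_iA$ and $p_kA$. The element $g=p_kp_i^{-1}$ satisfies $g^2=g-1$ on homology, so it preserves the homology of this torus. Reducing modulo $2$ we see that $g$ preserves the three branch points in the torus. As $g$ covers a rotation of order $3$, these points form a face. So $B$ is $j$-regular.

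\hfill $\square$

\subsection{Special pairs and double covers}

A missed pair $(c,d)$ of minimal sets is {\it special} if there are wide sets $L,L'$ such that $(L,d)$ and $(c,L')$ are missed.

\begin{lemma}\label{special}
For a special pair the following holds, after a cyclic permutation of the indices $1,2,3$.

1) $c$ is a non-separating simple closed geodesic with ends $\{e_1,e_3\}$ or $\{-e_1,-e_3\}$, and $d=p_3c$.

2) $Y=Y(L)$ and $Z=p_3^{-1}Y(L')$ are one-holed tori containing $c$. The torus $p_1Y=p_2Y$ is complementary to $Y(L')$.

3) There are disjoint simple closed geodesics $\alpha\subset Y$ and $\beta\subset Z$, each crossing $c$ once.
\end{lemma}

{\bf Proof.} By Lemma \ref{partner} and symmetry, $c$ and $d$ are non-separating simple closed geodesics and $Y(L),Y(L')$ are one-holed tori. Permute the indices so that $p_3c\subset Y(L')$. The curve $d$ is disjoint from $p_1c\cup p_2c$, so it lies in $Y(L')$. It does not cross $p_3c$, hence $d=p_3c$. By symmetry, $c$ is the one of the three distinct curves $p_i^{-1}d$ that lies in $Y$.

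Put $a=p_1^{-1}p_3$, $b=p_2^{-1}p_3$, $v=ab^{-1}$ and $w=a^{-1}b$. These elements cover rotations of order $3$ with respective axes
$$(-1,1,1),\qquad(-1,-1,1),\qquad(1,-1,1),\qquad(1,1,1).$$
By Lemma \ref{partner} the curves $ac,bc$ span the complement of $Y$, and $a^{-1}c,b^{-1}c$ span the complement of $Z$. In particular $c$ is disjoint from these four curves. So the ends of $c$ lie in different orbits of $a$, and also in different orbits of $b$. They are not antipodal, because $ac$ and $bc$ lie in one torus and so have a common end. This leaves the two possibilities in 1).

Let $x=[c]$. Since $a^{-1}x=x-ax$ and $b^{-1}x=x-bx$, we have $ax\cdot bx=a^{-1}x\cdot b^{-1}x$. Suppose that a prime $q$ divides this number. Then $ax$ and $bx$ are proportional modulo $q$, since they belong to the homology of a one-holed torus. The same holds for $a^{-1}x$ and $b^{-1}x$. So $x$ modulo $q$ is an eigenvector of $v$ and $w$, and these generate $G$. As $-1$ is a commutator in $G$, we get $q=2$. But $v$ does not preserve the pair of ends of $c$. This contradiction shows that $c$ crosses each of $vc$ and $wc$ exactly once.

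Consequently the arcs covered by $c,vc,v^2c$ form a $v$-invariant Jordan curve through three branch points. The other three branch points form an orbit of $v$, so they lie on one side of this curve. A neighborhood of the other side lifts to a one-holed torus. Thus the span $Y_v$ of $c\cup vc$ is $v$-invariant. Similarly the span $Y_w$ of $c\cup wc$ is $w$-invariant. The complement of $Y$ is $aY_w$, which is invariant under $awa^{-1}=v^{-1}$. Hence $Y=Y_v$. The complement of $Z$ is $a^{-1}Y_v=b^{-1}Y_v$, which is invariant under $a^{-1}va=w^{-1}$. Hence $Z=Y_w$. Applying $p_3$ to the complement of $Z$ we get 2).

The group $G/\pm1$ acts simply transitively on the edges of the octahedron. So the twelve curves $gc$ correspond, through their ends, to the twelve edges. The four edges that are neither adjacent nor opposite to the edge of $c$ correspond to $a^{\pm1}c$ and $b^{\pm1}c$. Therefore any two distinct edges that are neither adjacent nor opposite correspond to disjoint curves. If $c$ has ends $\{e_1,e_3\}$, let $\alpha\subset Y_v$ be the curve with ends $\{e_1,-e_2\}$, and let $\beta\subset Y_w$ be the curve with ends $\{e_2,e_3\}$. In the other case change all signs.

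\hfill $\square$

Let $\chi_j:\Gamma\to\mathbb F_2$ be the intersection with the class $\{e_j,-e_j\}$. Let $\Gamma_j$ be its kernel and put $C_j=\HH/\Gamma_j$. In Lemma \ref{special} we have $\chi_3(c)=1$.

\begin{lemma}\label{parity}
In the notation of Lemma \ref{special}, there is a geodesic set $K$ not containing $c$ with the following property. Let $A\subset Y$ and $B\subset Z$ be minimal sets different from $c$. Suppose that a geodesic of $A$ and a geodesic of $B$ have lifts to $C_3$ that do not cross. Then one of $A$, $B$ is a non-separating simple closed geodesic or is contained in $K$.
\end{lemma}

{\bf Proof.} The complement of the graph $\alpha\cup c\cup\beta$ is an essential annulus, so this graph is $\pi_1$-injective. Geodesics in $Y$ correspond to bi-infinite reduced paths in $\alpha\cup c$, and geodesics in $Z$ to such paths in $\beta\cup c$.

The preimage of the graph in $C_3$ consists of a circle covering $c$ twice, two $\alpha$-edges and two $\beta$-edges. Each of these four edges leaves the circle on one side and returns on the other. Unwrap the circle to a line, with vertices at the integers and period $4$. At each vertex there is one {\it leg} on each side of the line. Even legs are ends of $\alpha$-edges, and odd legs are ends of $\beta$-edges.

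A {\it passage} of a path is a piece that enters the line by one leg and leaves it by another. We consider all passages of our two lifted paths together with their translates by $4\mathbb Z$, and call them $A$-passages and $B$-passages. As the lifts do not cross, the legs of an $A$-passage never separate the legs of a $B$-passage in the cyclic order around the line. A passage is a {\it turn} if both its legs are on one side. If a turn of one path encloses a leg used by the other, then every passage of the other path through this leg is a shorter turn.

Each path uses either one or both of its two edges. Accordingly, the legs that it uses on either side form a progression with difference $4$ or $2$.

Suppose that the paths use equally many edges, so their legs alternate on each side. A shortest turn would enclose a shorter one, so there are no turns. Then any two $B$-passages are separated by an $A$-passage. Hence the $B$-passages define an increasing bijection between two progressions with the same difference, which must be a translation. This means that $B$ is the simple closed geodesic in the class $\beta c^r$ for some $r$.

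Otherwise we can assume that $A$ uses two edges and $B$ uses one, since the argument is the same in the opposite case. If some $A$-passage is not a turn, then its translates bound cells containing one $B$-leg on each side. This determines all $B$-passages, and $B$ is again of the form $\beta c^r$.

Suppose finally that all $A$-passages are turns. Assume that on one side there is a turn of length at least $4$, and take a shortest such turn. It is not an $A$-turn, since it would enclose a shorter $B$-turn, and all $B$-turns have length at least $4$. So it is a $B$-turn. Then it encloses a translate of each $A$-turn on that side, and these must have length $2$. In any case all $A$-passages have length $2$, that is, each goes exactly once around $c$. Define $K$ as the union of all geodesics in $Y$ or $Z$ with this property.

\hfill $\square$

\subsection{Sparse exchange of graphs}

Let $P_j,P_j'\subset\Delta$ be the cosets of $\Gamma$ that cover $p_j,p_j'$, and put $P=P_1\cup P_2\cup P_3$. Call $s\in P_j$ and $t\in P_j'$ {\it neighbors} if their graphs meet. This means that $t=s\varepsilon$, where $\varepsilon$ belongs to the set $E_j$ of elliptic elements covering $-e_j$. These elements are rotations of order $4$ with centers over the branch points $\pm e_j$. So $(\tr\varepsilon)^2=2$.

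All elements of $E_j$ induce the same automorphism of $C_j$. Indeed, put $\pm e_j$ at $z=0,\infty$. Then $C_j$ is the curve $u^2=x^8-1$, where $z=x^2$ and $y=xu$. The automorphism $(z,y)\mapsto(-z,\pm iy)$ has two lifts, $(x,u)\mapsto(\pm ix,u)$ and $(x,u)\mapsto(\mp ix,-u)$. Only the first has fixed points.

Fix a pair of neighbors $s_j,t_j$. Call the elements of $s_j\Gamma_j\cup t_j\Gamma_j$ {\it even}, and the other elements of $P_j\cup P_j'$ {\it odd}. We have just shown that {\it all neighbors of an even element are even}.

Let $\Gamma'$ be the kernel of $\Gamma\to H_1(C,\mathbb Z/6)$, and let $N\equiv1\pmod6$ be a prime. For $\varepsilon\in E_j$ put $\Lambda_\varepsilon=\Gamma'\rtimes\langle\varepsilon\rangle$, and let
$$\phi_\varepsilon:\Lambda_\varepsilon\to H_1(\Lambda_\varepsilon,\mathbb F_N)$$
be the natural map. It kills elliptic elements. It depends only on the class of $\varepsilon$ in $\Delta/\Gamma'$, which we call the {\it type} of $\varepsilon$. The next lemma is a computation in the homology of an abelian cover, of the kind used in \cite{Lo}.

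\begin{lemma}\label{homology}
If $\gamma\in\Gamma$ represents a $j$-regular geodesic, then $\phi_\varepsilon(\gamma^6)\ne0$ for all $\varepsilon\in E_j$.
\end{lemma}

{\bf Proof.} Let $\theta:\Gamma\to\mathbb F_N^*$ be a character with $\theta^6=1$. Let $\kappa:\Gamma\to\mathbb F_N$ be a cocycle, that is, $\kappa(xy)=\kappa(x)+\theta(x)\kappa(y)$. The map
$$\kappa'(x)=\sum_{i=0}^3\kappa(\varepsilon^ix\varepsilon^{-i})$$
is a homomorphism on $\Gamma'$, and it extends to $\Lambda_\varepsilon$. So it is enough to find $\theta,\kappa$ with $\kappa'(\gamma^6)\ne0$. Note that $\kappa(yx^6y^{-1})$ equals $6\theta(y)\kappa(x)$ if $\theta(x)=1$, and vanishes otherwise. A cocycle is given by its values on standard generators $a_1,b_1,a_2,b_2$, subject to $\kappa([a_1,b_1])+\kappa([a_2,b_2])=0$, where
$$\kappa([x,y])=(1-\theta(y))\kappa(x)+(\theta(x)-1)\kappa(y).$$
Let $n$ be the branch point under the center of $\varepsilon$.

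Suppose that $\gamma=a_1$ is non-separating. Let $\sigma$ be a half-turn covering $-1$ with center on the axis of $\gamma$, and put $h=\varepsilon^2\sigma\in\Gamma$. Then $\varepsilon^2\gamma\varepsilon^{-2}=h\gamma^{-1}h^{-1}$. Modulo $2$ the class of $h$ consists of $n$ and an end of $\gamma$, so it is independent of the class of $\gamma$. Thus there are four characters $\theta_2$ of order $2$ with $\theta_2(\gamma)=1$ and $\theta_2(h)=-1$. Choose one that is non-trivial on $\langle a_2,b_2\rangle$. Since $\varepsilon^2$ acts on homology as $-1$, the element $\varepsilon$ has no eigenvectors modulo $3$. So there is a character $\theta_3$ of order $3$ with $\theta_3(\gamma)=1$ and $\theta_3(\varepsilon\gamma\varepsilon^{-1})\ne1$. For $\theta=\theta_2\theta_3$ there is a cocycle with $\kappa(\gamma)=1$. Then $\kappa'(\gamma^6)=6(1-\theta(h))\neq0$.

Suppose that $\gamma=[a_1,b_1]$ is separating, and let $\{n,n',n''\}$ be the face on one of its sides. A suitable product $g$ of three half-turns over these points satisfies $g^2=\gamma^{\pm1}$. Put $h=\varepsilon^2g^{-1}\in\Gamma$. Then $\varepsilon^2\gamma\varepsilon^{-2}=h\gamma h^{-1}$, and the class of $h$ is $\{n',n''\}$. Let $\theta$ be the character of order $2$ given by intersection with $\{n,-n'\}$. It is non-trivial on both tori bounded by $\gamma$, so there is a cocycle with $\kappa(\gamma)=1$. It is trivial on $h$. It is also trivial on the torus bounded by $\varepsilon\gamma\varepsilon^{-1}$ that contains $\{-n,n',n''\}$. So the terms with odd $i$ vanish, and $\kappa'(\gamma^6)=12\ne0$.

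\hfill $\square$

Let $D=[\Delta:\Gamma']$, let $\nu$ be the first Betti number of $\Gamma'$, and put $m=4\nu D$. By a {\it quadric} we mean a set $\{x:(\tr\mu x)^2=2\}$, where $\mu\in{\rm SL}_2(\mathbb C)$.

\begin{definition}
A {\it test} is a finite subset $T\subset\Gamma$ that cannot be covered by $m$ quadrics. Its {\it translates} are the sets $xTy$ with $x,y\in\Delta$. A {\it regular row} is a coset $s\langle\gamma\rangle$, where $s\in P_j\cup P_j'$ and $\gamma\in\Gamma$ represents a $j$-regular geodesic.
\end{definition}

Since $p_j$ and $p_j'$ preserve $j$-regularity, the coset $\langle\gamma\rangle s$ is a regular row as well.

\begin{proposition}\label{exchange}
For each $j$ and each finite collection of tests there is a periodic set $U\subset P_j'$ such that:

1) $U$ meets every regular row in $P_j'$.

2) The set of neighbors of elements of $U$ contains no regular row, and no translate of a test from the collection.
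\end{proposition}

{\bf Proof.} For a test $T$ the system of equations
$$\det\mu_l=1\quad(1\le l\le m),\qquad\prod_{l=1}^m\bigl((\tr\mu_lx)^2-2\bigr)=0\quad(x\in T)$$
has no complex solutions. By the Nullstellensatz, the equations generate the unit ideal over a finitely generated subring of $\mathbb C$. Take one such ring for all our tests, containing the matrix entries of $\Delta$, and reduce modulo a maximal ideal. We get a homomorphism $\psi:\Delta\to Q={\rm PSL}_2(\mathbb F)$, with $\mathbb F$ finite, such that no $\psi(T)$ is covered by $m$ quadrics over $\mathbb F$. The same then holds for all translates of $T$. From now on $Q$ is fixed and $N$ tends to infinity.

For each type $\varepsilon$ choose representatives $g$ of the cosets $g\Lambda_\varepsilon$ in $\Delta$, and extend $\phi_\varepsilon$ to $\Delta$ by $\phi_\varepsilon(gx)=\phi_\varepsilon(x)$. Then $\phi_\varepsilon(s\varepsilon)=\phi_\varepsilon(s)$ for all $s\in\Delta$ and $\varepsilon\in E_j$. The maps $\psi$ and $\phi_\varepsilon$ factor through $\Delta/\Gamma_{(N)}$, where $\Gamma_{(N)}$ is the intersection of $\ker\psi$ with the kernel of $\Gamma'\to H_1(\Gamma',\mathbb F_N)$. This quotient group has order $O(N^\nu)$.

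Consider all triples $(a,\varepsilon,v)$, where $a\in Q$, $\varepsilon$ is a type and $v\in H_1(\Lambda_\varepsilon,\mathbb F_N)$. Mark each triple independently with probability $\rho=N^{-1/(2D)}$. Let $U$ be the set of $t\in P_j'$ such that $(\psi(t),\varepsilon,\phi_\varepsilon(t))$ is marked for every type $\varepsilon$. This set is periodic. There are at most $D$ types, so $U$ contains a given $t$ with probability at least $N^{-1/2}$. If $s$ has a neighbor $s\varepsilon\in U$, then
\begin{equation}\label{marked}
(\psi(s\varepsilon),\varepsilon,\phi_\varepsilon(s))\ \mbox{ is marked.}
\end{equation}

In a regular row $s\langle\gamma\rangle$ consider the $N$ elements $s\gamma^{6i}$, $0\le i<N$. By Lemma \ref{homology} each $\phi_\varepsilon$ takes distinct values on them. So a given row in $P_j'$ avoids $U$ with probability at most $(1-N^{-1/2})^N\le e^{-\sqrt N}$. For a given row in $P_j$, the probability that all its elements have neighbors in $U$ is at most $(D|Q|\rho)^N$. Modulo $\Gamma_{(N)}$ there are only $O(N^{2\nu})$ rows. Hence the claims about rows hold with probability tending to $1$.

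Suppose that each element $s$ of a translate $xTy\subset P_j$ has a neighbor $s\varepsilon_s\in U$. Put $a_s=\psi(s\varepsilon_s)$. Then $(\tr a_s^{-1}\psi(s))^2=2$, so the elements $a_s$ take more than $m$ values. By (\ref{marked}) at least $m+1$ distinct triples are marked among the triples $(a,\varepsilon,\phi_\varepsilon(s))$ with $s\in xTy$. The number of these triples is bounded independently of $N$. So this event has probability $O(\rho^{m+1})=o(N^{-2\nu})$. There are $O(N^{2\nu})$ translates modulo $\Gamma_{(N)}$, and the proposition follows.

\hfill $\square$

\subsection{Proof of Theorem \ref{blocking}}

We need one more lemma, which says that most sets $T(F)$ contain tests. Enumerate all tests once and for all.

\begin{lemma}\label{limits}
Let $T\subset\Delta$ be periodic, with $\Gamma_0$ and $C_0$ as in Section 2. Let $F_n$ be recurrent flats such that $T(F_n)$ is non-empty but contains no translate of any of the first $n$ tests. Let $A_n,B_n$ be the minimal sets on $C_0$ determined by $F_n$, and suppose that they converge to $L,L'$. Then $L$ and $L'$ are wide. Moreover, for all $t\in T$ and all minimal sets $A\subset L$, $B\subset L'$, the set $tA$ does not cross $L'$ and the set $tL$ does not cross $B$.
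\end{lemma}

{\bf Proof.} For hyperbolic $\gamma$ we have $\tr\mu\gamma^i=c_1\lambda^i+c_2\lambda^{-i}$ with $\lambda>1$, up to sign. So a quadric contains at most four powers of $\gamma$, and $\langle\gamma\rangle$ contains a test. If $L$ is a simple closed geodesic, represented by $\gamma\in\Gamma_0$, then $A_n=L$ for large $n$. Then $T(F_n)$ contains a translate of $\langle\gamma\rangle$, which is a contradiction. So $L$ is wide.

Suppose that $t\in T$ crosses a flat $\ell\times\ell'$, where $\ell$ projects into $A$ and $\ell'$ projects into $L'$. We claim that the set $I$ of all $x\in\Gamma_0$ such that $tx$ crosses $\ell\times\ell'$ contains a test. This is clear if $A$ is a closed geodesic.

Otherwise let $\xi^\pm$ be the endpoints of $\ell$. By recurrence there are distinct $x_i\in I$ such that $x_i\ell\to\ell$ with orientation, $x_i^{-1}o\to\xi^+$ and $x_io\to\xi^-$, where $o\in\ell$. The points $x_i\xi^-$ are distinct, because $\ell$ is not asymptotic to the axis of an element of $\Gamma_0$. The matrices $x_k$ converge projectively to a matrix $\pi$ of rank one, with image $\xi^-$ and kernel $\xi^+$. For fixed $i$ we have $x_ix_k\in I$ for all large $k$. If the quadric defined by $\mu$ contains infinitely many of these elements, then $\tr\mu x_i\pi=0$, that is, $\mu x_i\xi^-=\xi^+$. For given $\mu$ this holds for at most one $i$. So $I$ is not covered by $m$ quadrics. By Hilbert's basis theorem the same is true for a finite subset of $I$, and the claim is proved.

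Thus a translate of a fixed test consists of elements of $T$ crossing $\ell\times\ell'$. They cross all nearby flats as well. For large $n$ some $\Gamma_0\times\Gamma_0$-translate of $F_n$ is nearby, and we have a contradiction. The inverse of a test is a test, so the remaining claims follow by exchanging the factors.

\hfill $\square$

\begin{lemma}\label{three}
There is a finite collection of tests such that for each recurrent flat $F$ with $P(F)\ne\emptyset$, the set $P(F)$ contains an odd element, a regular row, or a translate of a test from the collection.
\end{lemma}

{\bf Proof.} Otherwise there is a sequence $F_n$ as in Lemma \ref{limits}, with $T=P$ and $C_0=C$, such that $P(F_n)$ contains no odd elements and no regular rows. Any minimal sets $c\subset L$ and $d\subset L'$ form a special pair. Use the notation of Lemma \ref{special}. For large $n$ we have $A_n\subset Y$ and $p_3^{-1}B_n\subset Z$. By part 2) of that lemma, $P(F_n)\subset P_3$.

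Write $F_n=\ell_1\times\ell_2$ and take an odd $s\in P_3$. No element of $s\Gamma_3$ crosses $F_n$. So the projections of $\ell_1$ and $s^{-1}\ell_2$ to $C_3$ do not cross. The sets $A_n$ and $p_3^{-1}B_n$ converge to wide sets containing $c$. So for large $n$ they are different from $c$ and do not lie in the set $K$ of Lemma \ref{parity}. Hence one of them is a non-separating simple closed geodesic. Its ends belong to a face, so at most one end is $\pm e_3$.

Since $P(F_n)$ is non-empty, it contains a coset $t\langle\gamma\rangle$, where $\gamma$ represents this geodesic. If one end is $\pm e_3$, then $\chi_3(\gamma)=1$ and the coset contains an odd element. If not, the coset is a regular row. This is a contradiction.

\hfill $\square$

{\bf Proof of Theorem \ref{blocking}.} {\it First exchange.} Apply Proposition \ref{exchange} for $j=1,2,3$ to the tests of Lemma \ref{three}, and let $U_1$ be the set of all {\it even} elements of the three resulting sets. Obtain $S_1$ from $P$ by adding $U_1$ and discarding all neighbors of elements of $U_1$. This set is periodic, and its graphs are disjoint. No odd element of $P$ was discarded. So Lemma \ref{three} gives:

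\smallskip
(a) Every recurrent flat crossed by $P$ is crossed by $S_1$.
\smallskip

Let $F$ be a flat that projects to a special pair $(c,d)$, with indices as in Lemma \ref{special}. Then $c$ is $2$-regular. The ends of $d$ are $\pm\{e_2,e_3\}$, so $\chi_2(d)=1$. By Proposition \ref{missed} some $t\in P_2'$ crosses $F$. Let $\gamma$ and $\delta$ generate the stabilizers in $\Gamma$ of the two factors of $F$. Both regular rows $t\langle\gamma\rangle$ and $\delta t\langle\gamma\rangle$ consist of elements crossing $F$. One of them is entirely even, so it meets $U_1$. Hence:

\smallskip
(b) Every flat that projects to a special pair is crossed by $S_1$.
\smallskip

We deduce the following property.

\smallskip
(c) There is a finite collection of tests such that for each recurrent flat $F$, the set $S_1(F)$ is empty or contains a translate of one of them.
\smallskip

Indeed, otherwise apply Lemma \ref{limits} to $T=S_1$, on a suitable cover $C_0$, and choose minimal sets $A\subset L$ and $B\subset L'$. There is a wide minimal set $B'$ that is not crossed by any $sA$, $s\in S_1$. If $L'$ contains a wide minimal set, take this set. If it does not, then each $sA$ is either disjoint from $L'$, or is a simple closed geodesic in $L'$, and geodesics of the second kind do not cross each other. So the complement of all $sA$ in $Y^\circ(L')$ contains an open pair of pants, and we let $B'$ be a non-simple closed geodesic in it. In the same way there is a wide minimal set $A'$ such that no $sA'$ crosses $B$.

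By (a), the projections to $C$ of $(A,B)$, $(A,B')$ and $(A',B)$ are missed pairs. The projection of a wide set is wide. So $(A,B)$ projects to a special pair, and this contradicts (b).

{\it Second exchange.} Apply Proposition \ref{exchange} for $j=1,2,3$ to the tests from (c), and let $U_2$ be the union of the three resulting sets. Obtain $S_2$ from $S_1$ by adding $U_2$ and discarding all neighbors of its elements. Again $S_2$ is periodic and its graphs are disjoint.

Let $F$ be a recurrent flat. If $S_1$ crosses $F$, then by (c) so does $S_2$. Otherwise, by (a), $F$ projects into a missed pair of minimal sets. By Proposition \ref{missed}, some $P_j'(F)$ contains a regular row, and this row meets $U_2$. So $S_2$ crosses all recurrent flats, and it is blocking.

\hfill $\square$

\section{Construction of complex surfaces}

In this section we prove Theorem \ref{cover}. Let $C=\HH/\Gamma$ and $S$ be as in that theorem. The graphs in $X=\HH\times\HH$ of all lifts of elements of $S$ will be called {\it planes}. They are totally geodesic and have constant negative curvature. By compactness, distinct planes are at distance at least some $r>0$.

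It may not be enough to branch along all the planes. If two planes are joined by a flat strip, then copies of the strip can line up in the cover to form a new flat. A similar effect produces short geodesics in the Kummer covers of cones in \cite{P}. To avoid it we use a tower of double covers, in which each plane serves only once and only on one sheet.

\subsection{Squares, strips and colors}

The space of isometric embeddings $\mathbb R^2\to X$ is compact modulo $\Gamma\times\Gamma$. The image of each embedding is a flat, so it is crossed by a plane, and transversal intersections are stable. Hence there are $R>0$ and $0<\eta<r/10$ with the following property. To each isometric embedding $\varphi:[0,R]^2\to X$ one can {\it assign} a plane $\Pi$ and a point $z$ with $\varphi(z)\in\Pi$, so that every isometric embedding $\eta$-close to $\varphi$ crosses $\Pi$ at an interior point of the square within $r/10$ of $z$. We make this assignment equivariant.

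A {\it strip} is a closed band in a flat whose two boundary lines lie in planes, and which contains no other line lying in a plane. If these planes are the graphs of $s$ and $t$, then the flat is $\ell\times s\ell$, where $\ell$ is the axis of $s^{-1}t$. So a strip is determined by its two planes, and it is translated along itself by a non-trivial element of $\Gamma\times\Gamma$. There are finitely many orbits of strips of bounded width.

The group $\Delta$ is virtually a surface group, so we can fix an embedding $\Delta\subset{\rm GL}_d(\mathbb Z)$. For a prime $q$ define the {\it $q$-label} of the graph of $s$ as the reduction of $s$ modulo $q$. If two planes have different $q$-labels, then so do their translates by any element of $\Gamma\times\Gamma$.

\begin{lemma}\label{labels}
Fix a base point in $X$. Given $l\geq 1$ pairs of distinct planes, all within distance $t\ge1$ of the base point, there is a prime $q=O(lt)$ such that the planes in each pair have different $q$-labels.
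\end{lemma}

{\bf Proof.} The corresponding elements of $\Delta$ have word length $O(t)$, so their entries are at most $e^{O(t)}$. For each pair choose a non-zero entry of the difference of the two matrices. The product of these integers is at most $e^{O(lt)}$ in absolute value. By Chebyshev's estimate it is not divisible by some prime $q=O(lt)$.

\hfill $\square$

There are finitely many orbits of pairs of planes at distance at most $R$. Choose a prime whose labels distinguish all these pairs, and call these labels {\it colors}. Number the colors that occur by $1,\dots,k$. So {\it distinct planes of one color are at distance greater than $R$}.

An {\it $h\times n$ rectangle} is an isometric embedding $[0,hR]\times[0,nR]\to X$, divided into $hn$ squares of side $R$. It is {\it $i$-rich} if at least $\frac{hn}{2k}$ of the planes assigned to its squares have color $i$. These planes are distinct, since a plane crosses a flat only once.

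\subsection{A tower of double covers}

\begin{proposition}\label{tower}
There are positive integers $h_i,n_i$ and ramified double covers
$$W_k\to\dots\to W_1\to W_0=X,$$
equivariant under a finite index subgroup $\Lambda=\Lambda'\times\Lambda''$ of $\Gamma\times\Gamma$, such that:

1) The branch locus of $W_i\to W_{i-1}$ consists of exactly one lift of each plane of color $i$.

2) No $i$-rich $h_i\times n_i$ rectangle has a continuous lift to $W_i$.

3) No strip of width at most $h_iR$ that is crossed by a plane of color $i$ has a continuous lift to $W_i$.
\end{proposition}

{\bf Proof.} Suppose that $W=W_{i-1}$ is constructed, with an action of a group $\Lambda$ that preserves colors. The map $W\to X$ is unbranched near the planes of color $i$, so each of them has $2^{i-1}$ lifts. The stabilizer of a plane projects injectively onto a finite index subgroup of $\Lambda'$, and there are finitely many orbits of planes. So after shrinking $\Lambda'$ we can assume that the stabilizer of each plane of color $i$ preserves each of its lifts. By Theorem \ref{branched} the universal cover $\widetilde W$ of the compact space $W/\Lambda$ is $\rm CAT(0)$.

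If a lifted rectangle or strip in $W$ crosses the branch locus of $W_i\to W$, then it does not lift to $W_i$, since a small circle around the crossing point does not. We will choose the branch locus at random so that this always happens. Let $n\ge h$. The constants $c_1,c_2$ below do not depend on $h$ and $n$. The constants in $O(\cdot)$ may depend on $h$, but not on $n$.

A lift of a rectangle to $\widetilde W$ is an isometric embedding. By convexity, two such lifts are $\eta$-close if their four corners are $\eta$-close. Covering numbers of balls in $\widetilde W$ grow at most exponentially with the radius. Hence there is a family of $O(e^{c_1n})$ lifted $i$-rich $h\times n$ rectangles, each with a corner in a fixed compact set, such that every lifted $i$-rich $h\times n$ rectangle is $\eta$-close to a translate of a member of the family.

For each member, consider the planes of color $i$ assigned to its squares, and take their lifts to $W$ through the assigned points. We call this set of lifts a {\it target}. It has at least $\frac{hn}{2k}$ elements. Every $\eta$-close lifted rectangle crosses all elements of the target, because distinct lifts of a plane of color $i$ are at least $r$ apart.

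A strip has finitely many lifts to $W$, since its interior meets the planes in a discrete set. So there are finitely many $\Lambda$-orbits of lifted strips of width at most $hR$ that are crossed by a plane of color $i$. By periodicity, a representative of each orbit crosses lifts of $n^2$ distinct planes of color $i$, which lie within distance $O(n^2)$ of the base point. Call these sets of lifts targets too.

Apply Lemma \ref{labels} to all pairs of planes under a common target. There are $O(n^4e^{c_1n})$ such pairs, so we get a prime $q=O(n^6e^{c_1n})$. Let $\Lambda(q)$ be the kernel of reduction modulo $q$ on $\Lambda$. Its index is at most $q^{2d^2}$. So the $\Lambda$-translates of targets form $O(e^{c_2n})$ orbits of $\Lambda(q)$. The planes under any one translate belong to distinct orbits of $\Lambda(q)$.

For each $\Lambda(q)$-orbit of planes of color $i$, choose equivariantly one of the $2^{i-1}$ lifts. Make these choices uniformly and independently. The probability that some translate of a target contains no chosen lift is
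$$O(e^{c_2n})\,(1-2^{-k})^{hn/(2k)}.$$
Fix $h=h_i>2^{k+1}kc_2$. For large $n=n_i$ this probability is less than $1$. So there is a choice that meets all translates of targets, and we fix it.

It remains to construct the double cover. We use the classical argument of \cite{Ko,At}. Replace $\Lambda$ by $\Lambda(q)$. Then $W/\Lambda$ is a bundle over $\HH/\Lambda'$ with connected fibers, and the chosen lifts project to a smooth curve $\Sigma$ that is an unramified cover of the base. After replacing $\Lambda''$ by a subgroup of index two, $\Sigma$ meets each fiber in an even number of points. So the punctured fiber has a class in $H^1(\cdot,\mathbb F_2)$ that is non-zero around each puncture. Shrink $\Lambda'$ so that this class is invariant under monodromy. The obstruction to extending it to $(W/\Lambda)\setminus\Sigma$ lies in $H^2(\HH/\Lambda',\mathbb F_2)$, and it vanishes after one more double cover of the base. The extended class defines a double cover branched along $\Sigma$, again with connected fibers. Let $W_i$ be its pullback to $W$.

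\hfill $\square$

\subsection{Proof of Theorem \ref{cover}}

Put $M=W_k/\Lambda$. Each branch curve in the tower is holomorphic and transversal to the fibers of both projections. So $M$ is a smooth complex surface, and its maps to $\HH/\Lambda'$ and $\HH/\Lambda''$ are holomorphic submersions with connected fibers. Locally $M$ is isometric to $X$, or to the double cover of $X$ branched along a plane. By Theorem \ref{branched} its universal cover $\widetilde M$ is $\rm CAT(0)$.

By Theorem \ref{flatplane} it is enough to show that $\widetilde M$ contains no Euclidean plane. This will also show that neither fibration is isotrivial, since otherwise $M$ would be finitely covered by a product of curves. Suppose that $E\subset\widetilde M$ is a Euclidean plane, and let $f:\widetilde M\to X$ be the projection.

{\bf Pieces of $E$.} Each component of the preimage of a plane is mapped by $f$ isometrically onto this plane, so it is convex and negatively curved. Hence its intersection with $E$ is empty, or is a point, a segment, a ray or a line. These intersections are at least $r$ apart. The lines among them are parallel, and they cut $E$ into closed {\it pieces}.

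The interior of a piece remains connected after we remove the points, segments and rays. On the remaining set $f$ is a flat totally geodesic immersion. Each tangent plane of $X$ with zero curvature is tangent to a unique flat. It follows that $f$ embeds the whole piece isometrically into a flat. In particular, each piece of finite width is mapped onto a strip. A geodesic contained in a plane lies in only one flat, so all pieces are mapped into the same flat.

{\bf All pieces are narrow and are not crossed.} Suppose that some piece has width $w\ge R$. Put $h=\lfloor w/R\rfloor$ if $w$ is finite, and $h=\max_i h_i$ otherwise. Let $n$ be a common multiple of all $n_i$. The image of the piece contains an $h\times n$ rectangle. For some $i$, at least $hn/k$ of the planes assigned to its squares have color $i$.

If $h\ge h_i$, this rectangle is covered by at most $2hn/(h_in_i)$ subrectangles of size $h_i\times n_i$. One of them is $i$-rich, which contradicts Proposition \ref{tower} 2). If $h<h_i$, the image of the piece is a strip that contradicts Proposition \ref{tower} 3). Hence all pieces have width less than $R$. By Proposition \ref{tower} 3) again, their images are not crossed by any plane.

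{\bf Narrow strips cannot form a Euclidean plane.} We now know that $f(E)$ is a band in a flat, and that no plane crosses it. So it contains no square of side $R$, and its width is less than $R$. Let $\ell\subset E$ be a line perpendicular to the boundaries of the pieces. Its image lies in a segment $J$ of length less than $R$. This segment meets at most one plane of each color, and meets it at a single point.

A double cover of a finite forest branched over at most one point is again a finite forest. So Proposition \ref{tower} 1) shows by induction that the preimage of $J$ in each $W_i$ is a finite forest. Hence every component of the preimage of $J$ in $\widetilde M$ is compact. But one of these components contains the line $\ell$. This contradiction proves Theorem \ref{cover}, and together with Theorem \ref{blocking} it proves Theorem \ref{main}.

\hfill $\square$

\begin{remark}
The proof of Theorem \ref{blocking} uses compactness, so we get no explicit bound on the genus of the fiber. Our metric is singular and has flat regions. We do not claim that $M$ has a smooth K\"ahler metric of negative sectional curvature.
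\end{remark}

\end{document}
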